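\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{claim}[theorem]{\indent\sc Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\Dom}{\mathrm{Dom}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Sing}{\mathrm{Sing}\,}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[Spectral convergence in all degrees]{Spectral convergence in all degrees for polarized K\"ahler manifolds with Ricci curvature bounded below}
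\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit of the spectrum of the Hodge Laplacian, on forms of every degree, along a sequence of polarized K\"ahler manifolds with Ricci curvature bounded below and bounded diameter. In degrees at least two this limit is known to differ in general from the spectrum of the Gromov-Hausdorff limit. We show that, along a subsequence, it is the union of the spectrum of the limit variety and the spectra of finitely many subvarieties of its singular set, with coefficients in polarized variations of Hodge structure. No assumption is made on the singularities. The same description holds for every sequence of projective manifolds of bounded degree. As consequences we obtain ordinary spectral convergence in all degrees below the complex codimension of the singular set, a semicontinuity theorem for all Betti numbers, and a criterion for a uniform spectral gap.
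\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the limit of the spectrum of the Hodge Laplacian, on forms of arbitrary degree, under Gromov-Hausdorff convergence with a Ricci curvature bound. We write $\lambda^k_1\le\lambda^k_2\le\cdots$ for the eigenvalues on $k$-forms, with multiplicity and including zero.

On functions the eigenvalues converge to those of the limit space. This is due to Fukaya \cite{fu} for bounded sectional curvature and to Cheeger-Colding \cite{cc} for a lower Ricci bound. Honda \cite{ho} proved the same on one-forms for noncollapsed sequences with a two-sided Ricci bound, and the upper bound was recently removed in \cite{one}. For noncollapsed sequences with a lower \emph{sectional} curvature bound, convergence in all degrees was recently obtained in \cite{alex}.

Under Ricci bounds, convergence fails in degree two, even for Ricci flat K\"ahler metrics. This was pointed out in \cite{ho}, using an example of Page and Kobayashi-Todorov \cite{kt}. The following variant shows that infinitely many eigenvalues can be responsible.

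Let $K_i$ be smooth quartic surfaces degenerating to a quartic $K$ with one node $x$, and equip them with their polarized Ricci flat metrics. One harmonic two-form $\eta_i$ concentrates at $x$ and is lost in the limit. Let $M$ be a fixed polarized K\"ahler manifold. For every eigenform $\alpha$ on $M$, the form $\eta_i\wedge\alpha$ is an eigenform on $K_i\times M$ which concentrates on $\{x\}\times M$. So the limit of the spectra of $K_i\times M$ contains an extra copy of the whole spectrum of $M$, shifted by two degrees.

One therefore has to ask what replaces spectral convergence in higher degrees. We answer this question for polarized K\"ahler manifolds.

Let $\mathcal{K}=\mathcal{K}(m,K_1,d_0)$ be the class of compact connected K\"ahler manifolds $(M,\omega_M)$ of complex dimension $m$ such that $[\omega_M]/2\pi$ is integral,
\[\mathrm{Ric}_M\ge K_1\quad\text{and}\quad\mathrm{diam}\,M\le d_0.\]
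Integrality prevents collapsing. Let $(X_i,\omega_i)\in\mathcal{K}$ and $X_i\stackrel{GH}{\to}X$. By Donaldson-Sun \cite{ds} and Liu-Sz\'ekelyhidi \cite[Theorems 1.1, 1.2 and their proofs]{ls}, the following hold along a subsequence.
\begin{itemize}
\item Orthonormal bases of sections of a fixed power of the polarizations give uniformly Lipschitz embeddings $X_i\hookrightarrow\PP^N$ of bounded degree. They converge to a homeomorphism from $X$ onto a normal projective variety, also denoted by $X$, and $X_i\to X$ as algebraic cycles.
\item We have $\omega_i=\omega_0+\ddb\varphi_i$ on $X_i$, where $\omega_0$ is a fixed multiple of the Fubini-Study form. The functions $\varphi_i$, which are multiples of the logarithms of the Bergman functions, are uniformly bounded and uniformly Lipschitz for $\omega_i$.
\end{itemize}
So we may assume that $\varphi_i$ \emph{converges uniformly} to some $\varphi\in C^0(X)$. This means that $\sup_{X_i}|\varphi_i-\varphi|\to0$ for a continuous extension of $\varphi$ to $\PP^N$. Writing $\omega_\phi:=\omega_0+\ddb\phi$, the limit K\"ahler current is $\omega:=\omega_\varphi$. A \emph{smoothing} of $\omega$ is a sequence of forms $\omega_{\phi_n}$ with $\phi_n\in C^\infty(\PP^N)$, such that $\phi_n\to\varphi$ uniformly on $X$ and $\omega_{\phi_n}\ge\epsilon\omega_0$ for some fixed $\epsilon>0$. We will see that smoothings exist.

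We next describe the objects which appear in the limit. A \emph{polarized (complex) variation of Hodge structure} of weight $c$ is a flat bundle $V$ with a flat sesquilinear form $Q$ and a smooth $Q$-orthogonal decomposition $V=\bigoplus_{p+q=c}V^{p,q}$, subject to two conditions. First, the form
\begin{align}\label{hodgemetric}
\sqrt{-1}^{\,p-q}(-1)^{c(c-1)/2}Q
\end{align}
is positive definite on $V^{p,q}$. This defines the Hodge metric. Second, the flat connection sends sections of $V^{p,q}$ to sums of $V$-valued one-forms of total types $(p+1,q)$ and $(p,q+1)$.

A \emph{Hodge pair} $(Z,V)$ consists of an irreducible subvariety $Z\subset\PP^N$ and a nonzero such variation on a smooth dense Zariski open subset of $Z$. A smooth K\"ahler form on $\PP^N$ and the Hodge metric define the space $L^2\Omega(Z;V)$ of square integrable $V$-valued forms. An \emph{ideal boundary condition} is a closed operator $d$ on this space with $d_{\min}\subset d\subset d_{\max}$ which makes it a complex \cite{ch,bl}. We denote by $\Spec^l(Z,V,\cdot)$ the list of eigenvalues of $dd^*+d^*d$ on $l$-forms. It is empty unless $0\le l\le2\dim Z$. If $Z$ is a point, then $\Spec^0$ consists of $\mathrm{rank}\,V$ zeros.

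Our main theorem reads as follows.

\begin{theorem}[Spectral convergence in all degrees]\label{main}
Let $X_i\stackrel{GH}{\to}X$ and $\omega$ be as above. After passing to a subsequence, there are finitely many Hodge pairs $(Z_a,V_a)$, $0\le a\le r$, with ideal boundary conditions, where $V_a$ has weight $c_a:=m-\dim Z_a$, such that the following hold.
\begin{enumerate}
\item{(Supports)} We have $(Z_0,V_0)=(X,\C)$, and $Z_a\subset\Sing X$ for $a\ge1$.
\item{(Uniqueness and discreteness)} The boundary condition is determined by the pair: a pair which arises from two sequences receives the same one from both. For every smooth K\"ahler form on $\PP^N$ the associated Laplacian has compact resolvent.
\item{(Spectra of the limit metric)} Along a smoothing of $\omega$, each eigenvalue in $\Spec^l(Z_a,V_a,\omega_{\phi_n})$ converges to a finite limit which depends only on $\varphi|_{Z_a}$. These limits form a list $\Spec^l(Z_a,V_a,\omega)$ with finitely many entries in each bounded interval.
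\item{(Spectral convergence)} For all $k$ and $j$, the eigenvalue $\lambda_j^k(X_i,\omega_i)$ converges to the $j$-th smallest entry of
\begin{align}\label{union}
\bigsqcup_a\Spec^{k-c_a}(Z_a,V_a,\omega).
\end{align}
\end{enumerate}
\end{theorem}

We write $\lambda^k_j(X)$ for the entries of $\Spec^k(X,\C,\omega)$. Since $X$ is normal, $c_a\ge2$ for $a\ge1$. Comparing (4) with \cite{cc,ho,one} then shows that for $k=0,1$ these are the eigenvalues of the Laplacian and of Gigli's Hodge Laplacian on the metric measure space $X$. For $k\ge2$ the spectra of the singular metric $\omega$ are \emph{defined} by (3), and we do not compare them with Gigli's operator.

The Ricci curvature is used only to produce the embeddings and the convergence of potentials. Theorem \ref{main} is a special case of the next result.

\begin{theorem}[Degenerations of projective manifolds]\label{proj}
Let $X_i\subset\PP^N$ be closed complex submanifolds of pure dimension $m$ and bounded degree. After passing to a subsequence, $X_i$ converges to a cycle with support $X$, and there are finitely many Hodge pairs $(Z_a,V_a)$ with ideal boundary conditions, where $Z_a\subset X$ and $V_a$ has weight $m-\dim Z_a$, with the following property. Statements (2), (3) and (4) of Theorem \ref{main} hold whenever $\omega_i=\omega_{\varphi_i}$ are K\"ahler metrics on $X_i$, $\varphi_i$ converges uniformly to $\varphi$, and $\omega=\omega_\varphi$ has a smoothing.

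If the limit cycle is reduced, then the pairs with $\dim Z_a=m$ are the components of $X$ with coefficients $\C$, and all other $Z_a$ lie in $\Sing X$.
\end{theorem}

This is of interest already for $\omega_i=\omega_0$, where (\ref{union}) is the spectrum of an actual direct sum of Laplacians. For functions and one-parameter degenerations, continuity of the spectrum is a theorem of Yoshikawa \cite{yo}, and the small eigenvalues were studied by Dai-Yoshikawa \cite{dy} and Cao \cite{cao}. Bei \cite{bei} treated the canonical bundle for degenerating metrics on a fixed manifold. For forms on a fixed variety with isolated singularities see Pardon-Stern \cite{ps} and Grieser-Lesch \cite{gl}.

We give three applications, parallel to those of \cite{ho} for one-forms. The first two concern the subsequence of Theorem \ref{main}. The first says in which degrees the naive statement survives.

\begin{corollary}[Ordinary spectral convergence]\label{range}
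Let $c$ be the complex codimension of $\Sing X$.
\begin{enumerate}
\item If $k<c$ or $k>2m-c$, then $\lambda_j^k(X_i)\to\lambda^k_j(X)$ for all $j$.
\item If $\Sing X$ is finite, then the limit spectrum in degree $m$ differs from that of $X$ only by finitely many zeros.
\item If $\lambda_j^m(X_i)\to\lambda^m_j(X)$ for all $j$, then the same holds in every degree.
\end{enumerate}
\end{corollary}

The example above shows that (1) can fail for $k=c$.

For the second application let $h_k$ be the number of zeros in (\ref{union}).

\begin{corollary}[Betti numbers and spectral gaps]\label{betti}
For large $i$ we have $b_k(X_i)\le h_k$ and $\chi(X_i)=\sum_k(-1)^kh_k$. The positive eigenvalues on $k$-forms are bounded away from zero if and only if $b_k(X_i)=h_k$ for large $i$.
\end{corollary}

The third follows by compactness.

\begin{corollary}[Uniform bounds]\label{bounds}
There are constants $C_1(j)$ and $C_2(j)$, depending also on $m,K_1,d_0$, with $C_1(j)\to\infty$ as $j\to\infty$, such that $C_1(j)\le\lambda^k_j(M)\le C_2(j)$ for all $M\in\mathcal{K}$ and $0\le k\le 2m$.
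\end{corollary}

\subsection{Ideas of the proof}
The geometric input is that the sequence $X_i$ is \emph{uniformly} bi-Lipschitz trivial along the strata of an algebraic stratification of the limit. We deduce this from Mostowski's theorem \cite{mo1}, applied to a single germ, namely the family of affine cones. Mostowski studied tangent cones of Lipschitz stratifications in \cite{mo2} and stratifications of families in \cite{mo3}.

We then pass to a limit of the de Rham complexes which keeps all forms of bounded energy, including those which concentrate. This limit is local and bi-Lipschitz invariant, for the reason behind Dodziuk's comparison of eigenvalues \cite{do}. So its analysis reduces, by induction, to that at a single point. There we use the inequality of Donnelly-Fefferman \cite{df}, with the logarithmic weight which Ohsawa \cite{oh} and Pardon-Stern \cite{ps} used at isolated singularities. It forces forms which concentrate at a point to be harmonic in the limit and of middle degree.

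These forms make up a flat bundle over each stratum, much as fibre cohomology does in adiabatic limits \cite{mm,lo}. Finally, the Hodge-Riemann relations recover the exact inner product, which the bi-Lipschitz charts determine only up to equivalence.

\subsection{The structure of the paper}
Section 2 proves uniform Lipschitz triviality. Section 3 constructs the limit complex and splits it according to the dimension of the support. Section 4 identifies the summands. Section 5 treats the dependence on the potential and proves the results above. Section 6 lists some questions.

We fix once and for all a nonprincipal ultrafilter on $\mathbf{N}$. Until subsection 5.2, limits in $i$ are taken along it, and statements about $i$ are meant for almost all $i$. Constants $C$ do not depend on $i$. A \emph{projective sequence} of dimension $m$ is a sequence as in Theorem \ref{proj}.

\section{Uniform Lipschitz triviality}

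We use the following known results.
\begin{enumerate}
\item[(2.1)]{(Lipschitz stratifications)} A germ of a complex analytic set in $\C^M$ has a bounded representative $\mathcal{Y}$, analytic subsets $\emptyset=S^{-1}\subset S^0\subset\cdots\subset S^M=\mathcal{Y}$ and a constant $C_0\ge1$ with the following properties. Each stratum $S^j\setminus S^{j-1}$ is empty or a complex manifold of dimension $j$. If $S^{j-1}\subset W\subset S^j$, then every $2$-Lipschitz vector field on $W$ which is tangent to the strata and bounded by $1$ extends to a $C_0$-Lipschitz vector field on $\mathcal{Y}$ tangent to the strata. See \cite{mo1} and \cite[Proposition 1.5]{pa}.
\item[(2.2)]{(Equations)} Let $W\subset\PP^N$ be reduced, of pure dimension and of degree at most $e$. Then the forms of degree $e$ vanishing on $W$ cut out $W$, and their differentials cut out its tangent space at each regular point. (Use cones over generic projections to hypersurfaces.)
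\item[(2.3)]{(Boundedness)} Let $T$ be an analytic set and $\mathcal{A}\subset T\times\PP^N$ a closed analytic subset. The set of $t$ whose fibre $\mathcal{A}(t)$ has dimension greater than $l$ is analytic. The sum of the degrees of the components of $\mathcal{A}(t)$ is locally bounded in $t$. A Hausdorff limit of algebraic sets of dimension at most $l$, for which this sum is bounded, is algebraic of dimension at most $l$. These follow from the theorems of Remmert, Chow (with parameters) and B\'ezout, and from the compactness of Chow varieties.
\end{enumerate}

\begin{proposition}[Uniformly Lipschitz tangent fields]\label{fields}
Let $W_i\subset\PP^N$ be reduced algebraic sets of pure dimension $m$ and bounded degree, with Hausdorff limit $W$. For each $l\ge0$ there is an algebraic set $A_l$ of dimension at most $l$ with the following property. Every $x\in W\setminus A_l$ has a neighbourhood in $\PP^N$ carrying uniformly bounded and uniformly Lipschitz vector fields $\xi_{1,i},\ldots,\xi_{l+1,i}$, which are tangent to $W_i$ at its regular points, and whose limits are $\C$-linearly independent at $x$.
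\end{proposition}

\begin{proof}
Let $\hat W_i\subset\C^{N+1}$ be the affine cone. Choose a tuple $f_{t_i}$ of $\binom{N+e}{N}$ forms spanning the space of forms in (2.2). Here $t_i$ is the vector of coefficients, which we rescale so that $t_i\to0$. Analytic germs satisfy the descending chain condition, so there is a minimal germ $T$ at $0$ containing almost all $t_i$. Put $\tau:=\dim T$, and apply (2.1) to the germ at the origin of
\[\mathcal{Y}:=\{(t,y)\in T\times\C^{N+1};\,f_t(y)=0\}\subset\C^M.\]
Put $j_0:=\tau+l+1$, and $S^j:=\mathcal{Y}$ for $j>M$.

Let $\mathcal{A}\subset T\times\PP^N$ be the intersection of $\{y=0\}$ with the closure of
\[\{(t,y,[y]);\,(t,y)\in S^{j_0},\ y\neq0\}.\]
This closure is analytic and $\mathcal{A}$ is nowhere dense in it, so $\dim\mathcal{A}\le\tau+l$. Hence the $t$ with $\dim\mathcal{A}(t)>l$ form a proper analytic subgerm of $T$. By minimality, $\dim\mathcal{A}(t_i)\le l$. By (2.3), $A_l:=\lim_i\mathcal{A}(t_i)$ is algebraic of dimension at most $l$.

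Let $x\in W\setminus A_l$, and choose unit vectors $y_i\in\hat W_i$ with $[y_i]\to x$. The points $[y_i]$ stay a definite distance away from $\mathcal{A}(t_i)$. By the definition of $\mathcal{A}$, there is therefore $\kappa\in(0,1)$, independent of $i$, such that $q:=(t_i,\rho y_i)$ satisfies
\[\dist(q,S^{j_0})\ge\kappa\rho\]
for all $\rho>0$ which are sufficiently small in terms of $i$. Put $\eta:=1/(2(N+1)C_0)$.

\begin{claim}\label{onY}
There are $r\in[\eta^M\kappa\rho,\rho]$, orthonormal vectors $e_1,\ldots,e_{l+1}\in y_i^\perp$, and $C_0$-Lipschitz vector fields $v_b$ on $\mathcal{Y}$ tangent to the strata, such that $|v_b(q)-(0,re_b)|\le C_0\eta r$.
\end{claim}

To see this, put $r_j:=\min\{\kappa\rho,\dist(q,S^j)\}$. Then $r_{j_0}=\kappa\rho$ and $r_M=0$. Let $j>j_0$ be the first index with $r_j\le\eta r_{j-1}$, and put $r:=r_{j-1}$. There is $q'\in S^j$ with $|q-q'|\le\eta r$, and then $\dist(q',S^{j-1})\ge r/2$. The space $T_{q'}S^j$ has dimension at least $\tau+l+2$, and its projection to the $t$-variables has rank at most $\tau$. So it contains orthonormal vectors $(0,e_1),\ldots,(0,e_{l+1})$ with $e_b\perp y_i$. The field which vanishes on $S^{j-1}$ and equals $(0,re_b)$ at $q'$ is $2$-Lipschitz. Extending it by (2.1) proves the claim.

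Write $v_b=(v_b',v_b'')$ for the $t$- and $y$-components. For $y\in\hat W_i$ with $|y|\le2$ put
\[v_b^\rho(y):=r^{-1}v_b''(t_i,\rho y).\]
Since $\rho/r\le C$, these fields are bounded and Lipschitz uniformly in $i$ and $\rho$. As $f$ vanishes on all strata, $\partial_tf(v_b')+\partial_yf(v_b'')=0$. At $(t_i,\rho y)$ the first term is $O(\rho^{e+1})$, and the second equals $\rho^{e-1}r\,d_yf_{t_i}(v_b^\rho(y))$. Hence
\[d_yf_{t_i}(v_b^\rho(y))=O(\rho).\]
Now fix $i$ and let $\rho\to0$ along a sequence. By the Arzel\`a-Ascoli theorem and (2.2), we obtain uniformly bounded and uniformly Lipschitz fields $v_{b,i}$ tangent to $\hat W_i$ at its regular points. Their values at $y_i$ are within $1/(2(N+1))$ of an orthonormal system in $y_i^\perp$.

Put $y_\infty:=\lim_iy_i$ and use the affine chart $\{\langle y,y_\infty\rangle=1\}$ of $\PP^N$. In this chart the fields $v_{b,i}(y)-\langle v_{b,i}(y),y_\infty\rangle y$ are tangent to $W_i$, and they are uniformly independent at $[y_i]$. Lipschitz extensions of them to the chart are the required $\xi_{b,i}$.
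\end{proof}

We state the consequence for two sequences at once. They may coincide.

\begin{theorem}[Product charts]\label{charts}
Let $X_i$ and $X_i'$ be projective sequences of dimension $m$, and let $W$ and $A_l$ be associated with $W_i:=X_i\cup X_i'$. Let $s\ge1$ and $x\in W\setminus A_{s-1}$. Then there are a linear subspace $P\subset\PP^N$ of codimension $s$ transverse to all $X_i$ and $X_i'$, a ball $B\subset\C^s$, an open set $O\subset P$, and uniformly bi-Lipschitz open embeddings $h_i:B\times O\to\PP^N$ such that
\[h_i^{-1}(X_i)=B\times(X_i\cap O),\qquad h_i^{-1}(X_i')=B\times(X_i'\cap O),\]
and such that $x$ lies in the image of $h:=\lim_ih_i$.
\end{theorem}

\begin{proof}
Take $s$ fields $\xi_{b,i}$ from Proposition \ref{fields}. By continuity they are tangent to $X_i$ and to $X_i'$ everywhere, and so are the fields $\sqrt{-1}\xi_{b,i}$. Take a subspace through $x$ of codimension $s$ which is transverse to the limit fields. By Bertini's theorem, an arbitrarily small perturbation $P$ of it is transverse to the countably many manifolds $X_i$, $X_i'$.

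Choose affine coordinates $(z,w)$ with $P=\{z=0\}$. Taking complex linear combinations with uniformly Lipschitz coefficients, we may assume that $dz_a(\xi_{b,i})=\delta_{ab}$ on a ball around $x$ whose size does not depend on the perturbation. Define $h_i(z,w)$ by starting at $(0,w)$ and following, for $b=1,\ldots,s$ in turn, the flow of $\xi_{b,i}$ for time $\mathrm{Re}\,z_b$ and that of $\sqrt{-1}\xi_{b,i}$ for time $\mathrm{Im}\,z_b$. The $z$-coordinate of $h_i(z,w)$ is $z$, so the inverse is obtained by running the flows backwards. Both maps are uniformly Lipschitz by Gronwall's inequality, and the flows preserve $X_i$ and $X_i'$.
\end{proof}

Note that the slices $F_i:=X_i\cap P$ form a projective sequence of dimension $m-s$.

\section{The limit complex}

\subsection{Construction}
In this subsection $Y$ is a closed Riemannian manifold, and $M_i\subset Y$ are closed submanifolds of a fixed dimension with their induced metrics. Forms are complex valued.

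Let $\mathcal{U}$ be the Hilbert space of bounded sequences $u_i\in L^2\Omega(M_i)$, modulo those with $\lim_i\|u_i\|=0$. Let $\Pi^\lambda_i$ be the spectral projection of the Hodge Laplacian of $M_i$ to $[0,\lambda]$, and $\Pi^\lambda$ the induced projection of $\mathcal{U}$.

\begin{definition}[Limit complex]
The \emph{limit complex} $H=H(M_i)$ is the closure of $\bigcup_\lambda\Pi^\lambda\mathcal{U}$. The operators $d$, $\delta=d^*$ and $D=d+\delta$ of $M_i$ induce bounded operators on each $\Pi^\lambda\mathcal{U}$. We use the same letters for their closures on $H$.
\end{definition}

These closures are orthogonal sums of bounded operators. Thus $\delta=d^*$, the operator $D$ is self-adjoint with domain $\Dom\,d\cap\Dom\,\delta$, and this domain is a core for $d$ and $\delta$. Put $\Delta:=D^2$, and let $\Pi$ be the projection onto $H$. We record four properties.

\begin{enumerate}
\item[(3.1)]{(Eigenvalues)} $\Delta$ has compact resolvent in degree $k$ if and only if, for each $\lambda$, the ranks of $\Pi^\lambda_i$ in degree $k$ are bounded. In this case $\lambda^k_j(H)=\lim_i\lambda^k_j(M_i)$, where a finite list is continued by $\infty$.

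\item[(3.2)]{(Functions)} $H$ is invariant under $C^0(Y)$, and hence under bounded Borel functions. Each $u=[u_i]\in H$ has a measure $\mu_u$, defined by $\int f\,d\mu_u=\lim_i\int_{M_i}f|u_i|^2$. Lipschitz functions preserve $\Dom\,d$ and $\Dom\,\delta$, and for smooth $f$
\[\|[d,f]u\|^2+\|[\delta,f]u\|^2\le2\int|\nabla f|^2d\mu_u.\]

\item[(3.3)]{(Description without $\delta$)} Let $G\subset\mathcal{U}$ be the closure of the set of $[u_i]$ for which $du_i$ is bounded in $L^2$. Let $E\subset\mathcal{U}$ be the closure of the set of $[dv_i]$ with $\lim_i\|v_i\|=0$. Then $G=E\oplus H$. Under $H=G/E$, the graph of $d$ is the image of the set of pairs $([u_i],[du_i])$.

\item[(3.4)]{(Products)} For a flat torus $\T$, the limit complex of $\T\times M_i\subset\T\times Y$ is the Hilbert tensor product $L^2\Omega(\T)\otimes H$. Products of smooth forms with elements of $\Dom\,d$ span a core for its differential.
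\end{enumerate}

Property (3.1) follows from the definition, and (3.4) from separation of variables. For (3.2), note that a bounded sequence with $Du_i$ bounded defines an element of $\Dom\,D$, because $\|u_i-\Pi_i^\lambda u_i\|\le\lambda^{-1/2}\|Du_i\|$. This applies to $fu_i$ when $u_i=\Pi^\lambda_iu_i$, and the inequality then follows from the Leibniz rule on $M_i$.

For (3.3), clearly $E,H\subset G$, and $E\perp H$ by integration by parts. Suppose that $u_i$ and $du_i$ are bounded. Choose $\lambda_i\to\infty$ so slowly that $[\Pi_i^{\lambda_i}u_i]=\Pi[u_i]$. Then $u_i-\Pi_i^{\lambda_i}u_i$ is the sum of an exact form with a primitive of norm at most $\lambda_i^{-1/2}\|u_i\|$, and a coexact form of norm at most $\lambda_i^{-1/2}\|du_i\|$. So $[u_i]\in E\oplus H$. Since $d$ commutes with $\Pi^\lambda_i$, we have $d\Pi[u_i]=\Pi[du_i]$. Conversely, if $u=[u_i]\in\Dom\,d$, then a sufficiently slow truncation $\Pi_i^{\lambda_i}u_i$ represents $u$, and its differential represents $du$.

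The \emph{support} of $u$ is that of $\mu_u$. By (3.2), $d$ and $\delta$ do not increase supports. For an open set $U$ put $H|_U:=1_UH$.

\begin{definition}[Flat operators and local isomorphisms]
Let $H$ and $H'$ be limit complexes.
\begin{enumerate}
\item Let $T:H|_U\to H'|_U$ be bounded, of degree zero, and commute with functions. It is \emph{flat} on an open set $U_0\subset U$ if $Tu\in\Dom\,d$ and $dTu=Tdu$ for all $u\in\Dom\,d$ with compact support in $U_0$.
\item A \emph{local isomorphism} over a bi-Lipschitz homeomorphism $h:U'\to U$ is a bounded invertible operator $\Phi:H|_U\to H'|_{U'}$ of degree zero with $\Phi f=(f\circ h)\Phi$, such that $\Phi$ and $\Phi^{-1}$ intertwine $d$ on compactly supported elements of $\Dom\,d$.
\end{enumerate}
\end{definition}

Flatness is a local property, by partitions of unity. Under a local isomorphism, $h_*\mu_{\Phi u}$ and $\mu_u$ are comparable.

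\begin{lemma}[Bi-Lipschitz invariance]\label{invariance}
Let $M_i'\subset Y'$ be a second sequence. Let $h_i:U'\to Y$ be uniformly bi-Lipschitz open embeddings with $h_i^{-1}(M_i)=M_i'\cap U'$. Then $h_i^*$ induces a local isomorphism over $h:=\lim_ih_i$.
\end{lemma}

\begin{proof}
A compact subset of $h(U')$ lies in $h_i(U')$. On forms supported in it, $h_i^*$ is uniformly bounded in $L^2$ and commutes with $d$. Both $G$ and $E$ are preserved by Lipschitz cutoff functions, since $f\,dv=d(fv)-df\wedge v$. So $h_i^*$ maps the compactly supported parts of $G$ and $E$ to those of $G'$ and $E'$. It intertwines $f$ with $f\circ h$, because $h_i\to h$ uniformly. The same applies to $h_i^{-1}$, and the lemma follows from (3.3).
\end{proof}

From now on $H=H(X_i)$ for a projective sequence of dimension $m$ and a smooth K\"ahler form $\omega$ on $\PP^N$. Theorem \ref{charts}, Lemma \ref{invariance} and (3.4) give, near each $x\in W\setminus A_{s-1}$, a local isomorphism
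\begin{align}\label{product}
H|_{h(B\times O)}\cong L^2\Omega(B)\otimes H(F_i)|_O.
\end{align}
Here we regard $B$ as a subset of a torus. Outside $W$ the complex $H$ vanishes.

\subsection{Analysis at a point}
Fix $x\in\PP^N$. Write $\omega=\ddb\rho$ near $x$, where $\rho=|z|^2+O(|z|^3)$ in suitable coordinates centred at $x$.

\begin{lemma}[Hardy inequality]\label{hardy}
There is a ball $U$ around $x$ such that every $u\in\Dom\,D$ of degree $k\neq m$ satisfies $\mu_u(\{x\})=0$ and
\[\int_U\frac{d\mu_u}{\rho\log^2\rho}\le C\left(\|u\|^2+\|Du\|^2\right).\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be the adjoint of $L=\omega\wedge$ on $X_i$. For $\theta=d\alpha$ with $\alpha=\sqrt{-1}\db\psi$ we have, as operators,
\[[\Lambda,\theta]=\{[\Lambda,d],\alpha\}+\{d,[\Lambda,\alpha]\},\]
where braces denote anticommutators. By the K\"ahler identities, $[\Lambda,d]$ and its adjoint are bounded by $\|Dv\|$ on a form $v$. Hence
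\begin{align}\label{DF}
|\langle[\theta,\Lambda]v,v\rangle|\le C(m)\,\big\||\partial\psi|v\big\|\,\|Dv\|.
\end{align}

For small $\epsilon>0$ put $\sigma:=\rho+\epsilon$, $\ell:=-\log\sigma$ and $\psi:=-\log\ell$. Then
\[\theta=\frac{\omega}{\sigma\ell}-\frac{\ell-1}{\sigma^2\ell^2}\sqrt{-1}\partial\sigma\wedge\db\sigma,\qquad|\partial\sigma|^2\le\sigma(1+C\sigma^{1/2}).\]
So, on a fixed small ball, the restriction of $\theta$ to $X_i$ has $m-1$ eigenvalues equal to $a:=1/(\sigma\ell)$, and one more eigenvalue $b$ with
\[\frac{1}{2\sigma\ell^2}\le b\le a,\qquad|\partial\psi|^2\le Cb.\]
The eigenvalues of $[\theta,\Lambda]$ on $k$-forms are $a(k-m)+\varepsilon(a-b)$ with $\varepsilon\in\{-1,0,1\}$. They are all at least $b$ if $k>m$, and all at most $-b$ if $k<m$. Thus (\ref{DF}) gives $\int b|v|^2\le C\|Dv\|^2$ for $k$-forms $v$ on $X_i$ supported in the ball. Insert a cutoff function and take the limit in $i$. This proves the inequality with $\sigma$ in place of $\rho$, first on $\Pi^\lambda\mathcal{U}$ and then on $\Dom\,D$. Now let $\epsilon\to0$.
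\end{proof}

\begin{proposition}[Points are removable]\label{points}
The following hold.
\begin{enumerate}
\item Every element of $1_{\{x\}}H$ has degree $m$ and lies in $\ker D$.
\item Let $H'$ be the limit complex of another projective sequence of dimension $m$. If $T:H|_U\to H'|_U$ is flat on $U\setminus\{x\}$, then it is flat on $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi_n:=\zeta(\log|\log\rho|-n)$ near $x$, extended by $1$, where $\zeta$ is smooth, equals $1$ on $(-\infty,0]$ and vanishes on $[1,\infty)$. Then $|\nabla\chi_n|^2\le C/(\rho\log^2\rho)$, and the supports of these gradients shrink to $x$. Let $u\in\Dom\,D$ have degree different from $m$. By Lemma \ref{hardy} and (3.2), $\chi_nu\to u$ and $D(\chi_nu)\to(1-1_{\{x\}})Du$. Since $D$ is closed,
\begin{align}\label{cut}
1_{\{x\}}Du=0\quad\text{and}\quad\chi_nu\to u\ \text{ in }\Dom\,D.
\end{align}

Let $w\in1_{\{x\}}H$. As $\Dom\,D$ is dense, Lemma \ref{hardy} shows that $w$ has degree $m$. By (\ref{cut}), $w$ is orthogonal to the range of $D$. This proves (1).

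For (2), let $u\in\Dom\,d$ have degree $k$ and compact support in $U$. If $k\neq m$, then by (\ref{cut}) and a cutoff, $u$ is a limit in $\Dom\,d$ of elements with compact support in $U\setminus\{x\}$. So $dTu=Tdu$. If $k=m$, we must show that
\[\langle Tu,\delta v\rangle=\langle Tdu,v\rangle\]
for all $v\in H'$ of degree $m+1$ in $\Dom\,D$. By (\ref{cut}) for $H'$, we may assume that $v$ vanishes near $x$. Then neither side changes if $u$ is replaced by $\chi_nu$ with $n$ large, and the identity holds by assumption.
\end{proof}

\subsection{Decomposition by the dimension of the support}
Let $H_s$ be the set of $u\in H$ such that $\mu_u$ is absolutely continuous with respect to the restriction of the Hausdorff measure $\mathcal{H}^{2s}$ to some countably $2s$-rectifiable set. For $s=0$ this means that $\mu_u$ is purely atomic. These are closed graded subspaces, invariant under functions and under local isomorphisms. They are mutually orthogonal, because the corresponding measures are mutually singular.

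\begin{theorem}[Compactness and splitting]\label{split}
The operator $\Delta$ has compact resolvent on $H$. Moreover $H=\bigoplus_{s=0}^mH_s$, and the projections onto the $H_s$ commute with $d$. The space $H_0$ is finite dimensional, lies in degree $m$, and is annihilated by $d$.
\end{theorem}

\begin{proof}
We use induction on $m$. For $m=0$ the $X_i$ are finite sets of bounded cardinality, and there is nothing to prove. Let $m\ge1$, and consider the chart (\ref{product}) with $s=1$ at a point of $W\setminus A_0$. We denote the local isomorphism by $\Phi$.

By induction, $L^2\Omega(\T)\otimes H(F_i)$ is the sum of the subcomplexes $L^2\Omega(\T)\otimes H_{s-1}(F_i)$, $1\le s\le m$. The measures of elements of the $s$-th one are of the type defining $H_s$. So outside the finite set $A_0$ the spaces $H_s$ span $H$ and their projections are flat. Since $1_{A_0}H\subset H_0$, they span $H$ everywhere. By Proposition \ref{points} (2), the projections are flat everywhere.

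\begin{claim}\label{localcompact}
If $u_n\to0$ weakly in $\Dom\,D$, and the $u_n$ are supported in a fixed compact subset of the chart, then $\|u_n\|\to0$.
\end{claim}

Indeed, by induction the operators $R:=(1+\Delta)^{-1}$ and $K:=\delta R$ are compact on $L^2\Omega(\T)\otimes H(F_i)$. They satisfy $1=dK+Kd+R$ on $\Dom\,d$. Put $v_n:=\Phi u_n$, and let $f$ be a cutoff function in $B\times O$ equal to $1$ on their supports. Then
\[v_n=d(fKv_n)+\big(fKdv_n+fRv_n-[d,f]Kv_n\big).\]
Since $v_n$ and $dv_n$ tend weakly to zero, both $fKv_n$ and the bracket tend to zero in norm. Applying $\Phi^{-1}$ gives $u_n=dw_n+o(1)$ with $\|w_n\|\to0$. Hence $\|u_n\|^2=\langle w_n,\delta u_n\rangle+o(1)\to0$, as claimed.

In degrees $k\ne m$, Lemma \ref{hardy} shows that bounded subsets of $\Dom\,D$ have uniformly small mass near $A_0$. Together with Claim \ref{localcompact} and a partition of unity, this gives compact resolvent in these degrees.

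On $X_i$, the number of eigenvalues in $[0,\lambda]$ in degree $m$ is at most $b_m(X_i)$ plus the corresponding numbers in degrees $m\pm1$. The Betti numbers are bounded in terms of $N$ and the degree \cite{mi}. So (3.1) gives compact resolvent in degree $m$ too. The last assertion now follows from Proposition \ref{points} (1).
\end{proof}

\section{Variations of Hodge structure}

\subsection{Identification of the summands}
The limit complex inherits the following structures.

\begin{enumerate}
\item[(4.1)]{(Types)} The type projections, $L$ and $\Lambda$ commute with the Laplacian of $X_i$. So they act on $H$, commute with functions, and preserve $\Dom\,D$ and each $H_s$. The operator $d$ sends type $(p,q)$ to types $(p+1,q)$ and $(p,q+1)$.

\item[(4.2)]{(Products with forms)} The wedge product with a smooth form $\alpha$ on $\PP^N$ preserves $G$ and $E$. It induces the operator $e(\alpha)=\Pi\,\alpha\wedge$ on $H=G/E$. The map $e$ is multiplicative and respects types. We have $e(df)=[d,f]$ and $e(\omega)=L$.

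\item[(4.3)]{(Intersection form)} By Stokes' theorem, $I(u,v):=\lim_i\int_{X_i}u_i\wedge\overline{v_i}$ descends to $G/E$. The operators $d$ and $e(\alpha)$ can be moved from one argument to the other by the usual rules.

\item[(4.4)]{(Hodge-Riemann relations)} Call $u\in H$ of degree $k\le m$ \emph{primitive} if $L^{m-k+1}u=0$. The decomposition of $H$ into the images under $L^j$ of the primitive elements of each type is orthogonal. For primitive $u$ of type $(p,q)$ and $0\le j\le m-k$,
\[\|L^ju\|^2=\frac{j!}{(m-k-j)!}\sqrt{-1}^{\,p-q}(-1)^{k(k-1)/2}I(L^{m-k}u,u).\]
These statements hold on every $X_i$, and so they hold on $H$.
\end{enumerate}

Fix $s$, and put $c:=m-s$ and $A_{-1}:=\emptyset$. Let $S$ be the set of points of $A_s\setminus A_{s-1}$ at which $A_s$ is smooth of dimension $s$.

\begin{theorem}[Structure of $H_s$]\label{vhs}
There are a polarized variation of Hodge structure $V$ of weight $c$ on $S$, possibly zero on some components, and a unitary operator
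\[\Psi:L^2\Omega(S;V)\to H_s\]
which raises degrees by $c$, commutes with functions, and identifies $d$ with an ideal boundary condition. Neither $V$ nor the boundary condition depends on the smooth K\"ahler form $\omega$.
\end{theorem}

\begin{proof}
For $s=0$ this follows from Theorem \ref{split} and (4.4), once we know that $H_0$ is supported in $A_0$. For any $s$, the charts (\ref{product}) with $s+1$ directions show that $H_s$ is supported in $A_s$. Since $\mathcal{H}^{2s}(A_s\setminus S)=0$, we have $H_s=1_SH_s$. From now on let $s\ge1$.

\begin{claim}\label{localsystem}
There is a flat bundle $V$ on $S$ such that, near every point of $S$, $H_s$ is locally isomorphic over the identity to the $L^2$ de Rham complex of $V$, shifted by $c$.
\end{claim}

Let $x=h(z_0,w_0)\in S\cap W$ in a chart (\ref{product}). There $H_s$ corresponds to $L^2\Omega(B)\otimes H_0(F_i)|_O$. By Theorem \ref{split}, $H_0(F_i)$ is finite dimensional, lies in degree $c$, and has zero differential. After shrinking $O$, its restriction to $O$ is a space $\C^n$ supported at $w_0$. If $n>0$, then $h(\cdot,w_0)$ is a bi-Lipschitz embedding of $B$ into $A_s$. By invariance of domain it covers a neighbourhood of $x$ in $S$. Since the $L^2$ de Rham complex is bi-Lipschitz invariant, $H_s$ is locally isomorphic to $L^2\Omega(S)\otimes\C^n$ near $x$.

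Now observe the following.
\begin{align}\label{constant}
\begin{split}
&\text{A flat operator between two such complexes is}\\
&\text{multiplication by a locally constant matrix.}
\end{split}
\end{align}
Indeed, it sends locally constant sections to locally constant sections, and it commutes with $f$ and with $df\wedge=[d,f]$. Applied to changes of chart, (\ref{constant}) defines $V$ and proves the claim.

Let $\Psi$ be the resulting map on compactly supported forms. We suppress it in the notation. By (4.2), $e(\alpha)$ acts as $\alpha|_S\wedge$, and in particular $L=\omega|_S\wedge$. In the lowest degree the type projections commute with functions. So they are given by locally bounded measurable projections $\pi^p$ of $V$, and
\[V=\bigoplus_{p+q=c}V^{p,q}\]
almost everywhere. By (4.2), the type of a general element of $H_s$ is its total type as a $V$-valued form.

\begin{claim}\label{unitary}
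There is a flat sesquilinear form $Q$ on $V$ for which the $V^{p,q}$ are orthogonal and (\ref{hodgemetric}) is positive. The resulting measurable Hodge metric is locally comparable to a constant one, and it makes $\Psi$ unitary.
\end{claim}

Let $v,v'$ be flat sections on a ball in $S$, and $\beta$ a smooth form of top degree with compact support in the ball. Let $\chi$ be a cutoff function equal to $1$ near that support. The number $I(\beta v,\chi v')$ does not depend on $\chi$. By (4.3) it vanishes when $\beta$ is the differential of a compactly supported form. So it equals $Q(v,v')\int_S\beta$ for a constant $Q(v,v')$. Using (4.3) and linearity over bounded functions, we get
\begin{align}\label{pairing}
I(\alpha v,\alpha'v')=(-1)^{c\deg\alpha'}\int_SQ(v,v')\,\alpha\wedge\overline{\alpha'}
\end{align}
for compactly supported $L^2$ forms $\alpha,\alpha'$ and bounded measurable sections $v,v'$. By type, the $V^{p,q}$ are $Q$-orthogonal.

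A $V$-valued $l$-form has degree $k=l+c$ in $H$, and $m-k=s-l$. So it is primitive in $H$ exactly when it is primitive on $S$. Moreover
\[(-1)^{k(k-1)/2}(-1)^{cl}=(-1)^{l(l-1)/2}(-1)^{c(c-1)/2}.\]
Substituting (\ref{pairing}) in (4.4), we obtain precisely the Hodge-Riemann formula on $S$ for the inner product defined by $\omega$ and (\ref{hodgemetric}). The Lefschetz and type decompositions are orthogonal for both inner products, so the two agree. Taking $l=0$ and using Claim \ref{localsystem}, we see that the Hodge metric is positive and locally comparable to a constant metric. Since $H_s=1_SH_s$, the isometry $\Psi$ extends to a unitary operator. This proves Claim \ref{unitary}.

By Claim \ref{localsystem}, $d_{\min}\subset d\subset d_{\max}$.

\begin{claim}\label{smooth}
The decomposition of $V$ is smooth and is a variation of Hodge structure.
\end{claim}

We work on a polydisc, in a flat trivialization. In the lowest degree of $H_s$ we have $\delta=0$. So the compactly supported elements of $\Dom\,D$ in this degree are the compactly supported $W^{1,2}$ sections. By (4.1), $\pi^p\in W^{1,2}_{\mathrm{loc}}\cap L^\infty_{\mathrm{loc}}$, and the condition on the connection in the definition of a variation holds almost everywhere. The ranks $\mathrm{tr}\,\pi^p$ are integer valued $W^{1,2}$ functions, hence constant.

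Let $\varpi$ be the Euclidean orthogonal projection onto $F^p:=\bigoplus_{p'\ge p}V^{p',c-p'}$. It is in $W^{1,2}_{\mathrm{loc}}$. Since $\db$ preserves $F^p$, we have $\db\varpi=\varpi(\db\varpi)(1-\varpi)$. Together with its adjoint this gives $[\varpi,d\varpi]=\db\varpi-\partial\varpi$. Applying $d$,
\[\partial\db\varpi=d\varpi\wedge d\varpi.\]
The same holds on almost every disc parallel to a coordinate axis, where the right hand side is a sum of Jacobians of $W^{1,2}$ functions. By Wente's lemma \cite{we}, a function on a disc with such a Laplacian is continuous. So on these discs $F^p$ is a continuous weakly holomorphic map to a Grassmannian, hence holomorphic.

By Claim \ref{unitary}, the flag $F^\bullet$ stays in a compact subset of the period domain. It is therefore a horizontal holomorphic map on each of these discs. The Schwarz lemma of Griffiths-Schmid \cite{gs} says that such maps are uniformly Lipschitz for the Poincar\'e metric. So all partial derivatives of $F^\bullet$ are locally bounded. Thus $F^\bullet$ is continuous, and hence holomorphic, on the polydisc. Finally $V^{p,q}$ is the $Q$-orthogonal complement of $F^{p+1}$ in $F^p$, so it is smooth. This proves the claim.

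It remains to change $\omega$. The complex $G/E$, the action of functions and the form $I$ do not depend on it. The identification between the two realizations of $G/E$ is given by the projections $\Pi$, which preserve types. So $V$, $Q$, the Hodge decomposition and $\Dom\,d$ are unchanged.
\end{proof}

\subsection{Uniqueness of the boundary condition}

\begin{theorem}[Extension of flat operators]\label{unique}
Let $H$ and $H'$ be the limit complexes of two projective sequences of dimension $m$. Let $T:H_s|_U\to H_s'|_U$ be bounded, of degree zero, and commute with functions. If $s\ge1$, assume that $T$ is flat outside a relatively closed set $\Sigma$ with $\mathcal{H}^{2s-1}(\Sigma)=0$. Then $T$ is flat on $U$.
\end{theorem}

\begin{proof}
We use induction on $s$. For $s=0$ both differentials vanish. Let $s\ge1$, and take the sets $A_l$ for the union of the two sequences. Extend $T$ by zero to the other summands. By Proposition \ref{points} (2), it suffices to prove flatness near each point of $U\cap W\setminus A_0$.

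Use Theorem \ref{charts} with one direction for both sequences. In this chart $T$ becomes
\[\hat T:L^2\Omega(B)\otimes H_{s-1}(F_i)|_O\to L^2\Omega(B)\otimes H_{s-1}(F_i')|_O.\]
Apply Theorem \ref{vhs} to the two sequences of slices, using the algebraic sets associated with their union. Then both $H_{s-1}(F_i)$ and $H_{s-1}(F_i')$ are $L^2$ de Rham complexes of flat bundles on one manifold $S'$ of dimension $s-1$.

By (\ref{constant}), $\hat T$ is given by a flat bundle homomorphism on the complement of $h^{-1}(\Sigma)$ in $B\times(S'\cap O)$. A closed $\mathcal{H}^{2s-1}$-null set does not locally disconnect a manifold of real dimension $2s$. So the homomorphism extends flatly across $h^{-1}(\Sigma)$, and it is constant along $B$. Thus $\hat T=1\otimes T'$, where $T'$ is bounded and is flat outside an algebraic set of dimension at most $s-2$. By induction $T'$ is flat on $O$. By the core property in (3.4), $\hat T$ is flat on $B\times O$.
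\end{proof}

\begin{corollary}[Decomposition into Hodge pairs]\label{pairs}
There are finitely many Hodge pairs $(Z_a,V_a)$, with ideal boundary conditions determined by the pairs, such that for every smooth K\"ahler form on $\PP^N$
\[H\cong\bigoplus_aL^2\Omega^{\bullet-c_a}(Z_a;V_a)\]
unitarily, as complexes and as modules over functions.
\end{corollary}

\begin{proof}
Let the $Z_a$ be the closures of those components of the manifolds $S$, for $0\le s\le m$, on which $V\neq0$. The projection of $H_s$ onto one component is flat outside an algebraic set of dimension less than $s$. By Theorem \ref{unique} it commutes with $d$. With Theorems \ref{split} and \ref{vhs}, this gives the decomposition.

Suppose that two sequences give the same pair, up to isomorphism over a dense Zariski open set. The weight determines $m$. Apply Theorem \ref{unique} to the induced partial isometry $H_s\to H_s'$ and to its adjoint. It follows that the two boundary conditions agree.
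\end{proof}

\begin{remark}[Eigenforms]
Let $u_i$ be eigenforms of unit norm on $(X_i,\omega)$ with bounded eigenvalues. Then $[u_i]\in H$ is an eigenform $(u^a)_a$ of unit norm of the direct sum, and the measures $|u_i|^2\,d\mathrm{vol}_{X_i}$ converge to $\sum_a|u^a|^2\,d\mathrm{vol}_{Z_a}$.
\end{remark}

\section{Spectral convergence}

\subsection{Dependence on the potential}
The next lemma rests on the first variation of an eigenvalue in a K\"ahler class. For functions this variation is computed in \cite{ajk}.

\begin{lemma}\label{potential}
Consider either the de Rham complex of a compact K\"ahler manifold $Z$ of dimension $m$, or a summand $L^2\Omega(Z;V)$ of Corollary \ref{pairs}. Let $\omega$ and $\omega'=\omega+\ddb\phi$ be smooth K\"ahler forms, on $Z$ in the first case and on $\PP^N$ in the second. Then in each degree the multiplicity of zero is the same for both, and the $j$-th positive eigenvalues $\lambda,\lambda'$ satisfy
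\[\left|\frac1\lambda-\frac1{\lambda'}\right|\le C(m)\sup_Z|\phi|.\]
\end{lemma}

\begin{proof}
The resolvent is compact, so $d$ has closed range, and the multiplicity of zero is the dimension of the cohomology. Put $\theta:=\ddb\phi$ and consider the metrics $\omega+t\theta$, $0\le t\le1$. Diagonalizing $\theta$ at a point gives
\[\frac{d}{dt}\|u\|_t^2=-\langle Nu,u\rangle_t,\qquad N:=[\theta,\Lambda_t].\]

Fix $t$, and let $E_\lambda$ be an eigenspace of $\Delta$, summed over all degrees. It is preserved by $\Lambda$, $\partial$, $\db$ and their adjoints. On it $\partial$ and $\db$ have norm at most $\sqrt{\lambda}$. We have
\[\theta\wedge=\sqrt{-1}\big(\partial\,\db\,\phi-\partial\,\phi\,\db+\db\,\phi\,\partial-\phi\,\db\,\partial\big),\]
where the right hand side is a sum of compositions of operators. Pair this identity with two elements of $E_\lambda$ and move the outer derivatives to the second one. We obtain
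\begin{align}\label{Nbound}
|\langle Nu,u\rangle|\le C(m)\,\lambda\sup_Z|\phi|\,\|u\|^2\qquad(u\in E_\lambda).
\end{align}
In the second case all these identities pass from $X_i$ to the eigenspaces of $H$. The operators involved preserve the summand, whose elements are supported in $Z$. So (\ref{Nbound}) holds in both cases.

On the range of $d$ consider the compact quadratic form
\[q_t(b):=\min\{\|u\|_t^2;\,du=b\}.\]
Its eigenvalues relative to $\|b\|_t^2$, in degrees $l$ and $l+1$, are together the reciprocals of the positive eigenvalues of $\Delta$ in degree $l$. By first order perturbation theory they are Lipschitz in $t$, with one-sided derivatives of the form
\[-\langle Nu,u\rangle+\lambda^{-1}\langle Nb,b\rangle.\]
Here $b\in E_\lambda$ is a unit eigenvector, and $u\in E_\lambda$ is its minimal primitive, so that $\|u\|^2=1/\lambda$. By (\ref{Nbound}), each term is at most $C(m)\sup_Z|\phi|$ in absolute value.
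\end{proof}

In particular the numbers $\kappa_j:=(1+\lambda_j)^{-1}$, where zero eigenvalues are now included, change by at most $C(m)\sup_Z|\phi|$.

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{proj}]
Take the pairs of Corollary \ref{pairs}. Statement (2) follows from that corollary and Theorem \ref{split}.

We prove (3) for a pair $(Z,V)$ with $s=\dim Z\ge1$, the case of a point being trivial. By Lemma \ref{potential}, the numbers $\kappa_j$ converge along a smoothing, uniformly in $j$, to limits depending only on $\varphi|_Z$. In particular these limits tend to zero as $j\to\infty$. It remains to show that they are positive.

Let $l<2s$. In a small ball choose compactly supported smooth $V$-valued forms $\alpha_1,\ldots,\alpha_j$ of degree $l$ and $\beta_1,\ldots,\beta_j$ of degree $2s-l-1$ with $I(d\alpha_a,\beta_b)=\delta_{ab}$. We have $\omega_{\phi_n}\ge\epsilon\omega_0$, and the volume of $Z$ does not depend on $n$. So the norms of $d\alpha_a$ and $d\beta_b$ are bounded independently of $n$. If $du=\sum_ax_ad\alpha_a$, then $|x_b|=|I(u,d\beta_b)|\le C\|u\|$. Hence the form $q$ in the proof of Lemma \ref{potential} is uniformly positive on the span of the $d\alpha_a$. This bounds the $j$-th positive eigenvalue from above in degrees $l$ and $l+1$, and (3) follows.

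For (4), let $\kappa_j^k(\phi)$ be the number associated with the $j$-th entry of (\ref{union}) for $\omega_\phi$. If $\omega_\phi$ is a smooth K\"ahler form on $\PP^N$, then (3.1) and Corollary \ref{pairs} give
\begin{align}\label{smoothlimit}
\lim_i\kappa^k_j(X_i,\omega_\phi)=\kappa_j^k(\phi).
\end{align}
Choose a countable $C^0$-dense set of such $\phi$. Then choose a subsequence along which the cycles $X_i$ converge to their ultralimit, and (\ref{smoothlimit}) holds as an ordinary limit for these $\phi$ and all $j,k$. By Lemma \ref{potential} it then holds for all such $\phi$.

Now let $\omega_i$ and $\omega$ be as in the theorem, and let $\omega_{\phi_n}$ be a smoothing. Lemma \ref{potential} on $X_i$ gives
\[\limsup_{i\to\infty}\left|\kappa_j^k(X_i,\omega_i)-\kappa^k_j(\phi_n)\right|\le C(m)\sup_X|\varphi-\phi_n|.\]
Letting $n\to\infty$ proves (4).

Finally, suppose that the limit cycle is reduced. Near a regular point of $X$, the manifold $X_i$ is a branched covering of degree one of a polydisc in $X$, that is, a graph. These graphs converge smoothly. By Lemma \ref{invariance}, $H$ is locally isomorphic there to the ordinary $L^2$ de Rham complex of $X$. So no $Z_a$ of dimension less than $m$ meets the regular set. On the regular set $V$ has rank one, and it is spanned by the class of the constant function $1$.
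\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{proj}, we only have to find a smoothing of $\omega$. The embeddings are uniformly Lipschitz, so $\omega_i\ge\epsilon\omega_0$ for some $\epsilon\in(0,1)$. Since $X_i\to X$ smoothly over the regular set, $\varphi$ is $(1-\epsilon)\omega_0$-plurisubharmonic there. As $\varphi$ is continuous and $X$ is normal, the same holds on all of $X$ \cite[\S1]{de}.

By Coman-Guedj-Zeriahi \cite[Corollary 1.2]{cgz}, such a function is the decreasing limit on $X$ of smooth $(1-\epsilon)\omega_0$-plurisubharmonic functions $\phi_n$ on $\PP^N$. The convergence is uniform by Dini's theorem, and $\omega_{\phi_n}\ge\epsilon\omega_0$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{range}]
A pair with $a\ge1$ contributes to (\ref{union}) exactly in the degrees $c_a\le k\le2m-c_a$, and $c_a\ge c$. This gives (1). A point contributes finitely many zeros in degree $m$, which gives (2). Every pair contributes in degree $m$. So the hypothesis of (3) forces $r=0$.
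\end{proof}

\begin{proof}[Proof of Corollary \ref{betti}]
Let $\epsilon>0$ be smaller than all positive entries of (\ref{union}), in all degrees. For large $i$ there are exactly $h_k$ eigenvalues in $[0,\epsilon)$ on $k$-forms of $X_i$, and all of them tend to zero. Exactly $b_k(X_i)$ of them vanish. This gives the inequality and the criterion. The positive ones cancel in the alternating sum, which gives the formula for $\chi(X_i)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bounds}]
By Gromov's compactness theorem, Theorem \ref{main} applies to a subsequence of any sequence $X_i$ in $\mathcal{K}$. The list (\ref{union}) has infinitely many entries, so $\lambda^k_j(X_i)$ cannot tend to infinity for fixed $j$. It has finitely many entries in each bounded interval, so $\lambda^k_{j_i}(X_i)$ cannot stay bounded when $j_i\to\infty$.
\end{proof}

\section{Questions}

We close with four problems which are not settled here.

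For a one-parameter algebraic degeneration, the graded pieces of the nearby cycles are pure Hodge modules \cite{sa}, and so they also define a finite collection of Hodge pairs.
\begin{enumerate}
\item[\textbf{(Q6.1)}] Are the flat bundles in Theorem \ref{proj} those of the semisimplified nearby cycle sheaf? In particular, does the spectrum converge along the whole family?
\end{enumerate}

Our boundary conditions are canonical by Theorem \ref{unique}, but we have not shown that they are the only ones.
\begin{enumerate}
\item[\textbf{(Q6.2)}] Is $d_{\min}=d_{\max}$ for these pairs, and do the harmonic forms compute intersection cohomology, as the conjecture of Cheeger-Goresky-MacPherson \cite{cgm} suggests?
\item[\textbf{(Q6.3)}] For which $k\ge2$ are the numbers $\lambda_j^k(X)$ the eigenvalues of Gigli's Hodge Laplacian on $X$?
\end{enumerate}

Finally, the polarization is essential for the statement. For a crepant resolution of $\C^3/\mathbf{Z}_3$, harmonic forms of degrees two and four concentrate at a point as the exceptional divisor shrinks.
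\begin{enumerate}
\item[\textbf{(Q6.4)}] Does Theorem \ref{main} hold for noncollapsed K\"ahler manifolds without a polarization, if arbitrary shifts of degree are allowed?
\end{enumerate}

\end{document}
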